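\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\z}{\mathbf z}

\begin{document}

\title[Quasilinear KdV equations on the circle]{Unconditional well-posedness for quasilinear Korteweg-de Vries equations on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the equation $u_t+a(u)u_{xxx}+b(u)u_xu_{xx}+F(u,u_x)=0$, with $a>0$, is unconditionally locally well-posed in $H^s(\T)$ for $s>\frac32$, for data of any size. This class contains the Hamiltonian quasilinear KdV equation, for which well-posedness was known in $H^4$, and the nondegenerate $K(m,n)$ and Harry Dym equations. For these equations we also obtain \textit{a priori} estimates and existence of solutions in $H^s(\T)$ for every $s>1$, that is, at every Sobolev regularity above the energy space. The proofs use a change of variables, Strichartz estimates on short time intervals and modified energies.
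\end{abstract}

\maketitle

\section{Introduction}

We study the initial value problem (IVP) for the quasilinear equations of Korteweg-de Vries (KdV) type
\begin{equation}\label{Q}
\left\{\begin{array}{l}
u_t+a(u)u_{xxx}+b(u)u_xu_{xx}+F(u,u_x)=0,\\
u(0,\cdot)=u_0,
\end{array}\right.
\end{equation}
on the circle $\T=\R/2\pi\mathbb Z$. The unknown takes its values in an open interval $J\subset\R$, the functions $a,b\in C^\infty(J)$ and $F\in C^\infty(J\times\R)$ are real, and $a>0$. The main example is the Hamiltonian equation
\begin{equation}\label{qKdV}
u_t+\partial_x\big(a(u)u_{xx}+\tfrac12a'(u)u_x^2+f'(u)\big)=0 .
\end{equation}
Its conserved energy $\int\frac12a(u)u_x^2-f(u)$ controls the $H^1$ norm as long as $u$ stays in a compact subset of $J$. Further examples, with $J=(0,\infty)$, are the $K(m,n)$ equations $u_t+(u^m)_x+(u^n)_{xxx}=0$ of Rosenau and Hyman \cite{RH} and the Harry Dym equation $u_t+u^3u_{xxx}=0$. In all these cases
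\begin{equation}\label{cubic}
F(u,p)=c_3(u)p^3+c_1(u)p .
\end{equation}

The local theory for third order equations with nonlinear dispersion goes back to Craig, Kappeler and Strauss \cite{CKS}; see also Akhunov, Ambrose and Wright \cite{AAW}. Mietka \cite{Mi} proved that \eqref{qKdV} is locally well-posed in $H^k$ for $k\ge4$. Iandoli \cite{Ia} treated more general Hamiltonian densities, depending on $(x,u,u_x)$, in $H^s(\T)$ for $s>\frac92$. Degenerate dispersion, which we do not consider, was studied by Germain, Harrop-Griffiths and Marzuola \cite{GHM}. As far as we know, no well-posedness result below $H^4(\T)$ is available for \eqref{qKdV} with a general coefficient $a$.

Much more is known in the semilinear case. The generalized KdV equations are locally well-posed in $H^{\frac12}(\T)$ by the work of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. Molinet and Tanaka \cite{MT} showed that for $s>\frac12$ uniqueness is \textit{unconditional}, in the sense that it holds in $L^\infty_TH^s$ with no auxiliary norm. It is natural to ask whether dispersion gives a comparable gain for \eqref{Q}. Here the leading coefficient is only as regular as the solution, and on the circle there is no local smoothing to compensate for the derivatives in the nonlinearity.

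We answer this question by solving \eqref{Q} whenever $\partial_xu_0\in H^{\frac12+}(\T)$. To define solutions, let $a_0'=a$, $2b_0=b-3a'$ and $F_0(u,p)=F(u,p)-(a''+b_0')(u)p^3$. The equation becomes
\begin{equation}\label{weak}
u_t+\cA(u)=0,\qquad \cA(u)=\partial_x^3a_0(u)+\partial_x\big(b_0(u)u_x^2\big)+F_0(u,u_x).
\end{equation}

\begin{definition}\label{def}
A solution of \eqref{Q} on $[0,T]$ is a function $u\in L^\infty(0,T;H^1(\T))$, with values in a compact subset of $J$, such that $u_x^3$ and $F(u,u_x)$ are integrable on $(0,T)\times\T$, equation \eqref{weak} holds in the sense of distributions, and $u(0)=u_0$.
\end{definition}

\begin{remark}
The equation gives $u_t\in L^1(0,T;H^{-2})$, so the initial condition makes sense. If $u\in L^\infty(0,T;H^s)$, then $u\in C([0,T];H^{s'})$ for all $s'<s$.
\end{remark}

\begin{theorem}\label{main}
Let $s>\frac32$, $R>0$, and let $\cK\subset J$ be compact.

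\noindent\underline{\it Existence:} There is $T=T(s,R,\cK)>0$ such that, for every $u_0$ with values in $\cK$ and $\|u_0\|_{H^s}\le R$, the IVP \eqref{Q} has a solution $u\in C([0,T];H^s(\T))$.

\noindent\underline{\it Uniqueness:} On any time interval $[0,T']$ there is at most one solution in the class $L^\infty(0,T';H^s(\T))$.

\noindent\underline{\it Continuity:} On this set of data, the map $u_0\mapsto u$ is continuous from $H^s(\T)$ to $C([0,T];H^s(\T))$.
\end{theorem}

For general $F$ the exponent cannot be lowered: if $s\le\frac32$, then $u_x$ may be unbounded and $F(u,u_x)$ need not be integrable. Under \eqref{cubic} we can go further.

\begin{theorem}\label{second}
Assume \eqref{cubic}. Let $s>1$, $R>0$, and let $\cK\subset J$ be compact. There are $T,C>0$, depending on $(s,R,\cK)$, such that for every $u_0$ with values in $\cK$ and $\|u_0\|_{H^s}\le R$ the IVP \eqref{Q} has a solution on $[0,T]$ with
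\begin{equation}\label{apriori}
\|u\|_{L^\infty(0,T;H^s)}+\|u_x\|_{L^6((0,T)\times\T)}\le C .
\end{equation}
If in addition $u_0\in H^{s'}$ for some $s'>\frac32$, then this solution belongs to $C([0,T];H^{s'})$.
\end{theorem}

\begin{corollary}\label{cor}
Let $u$ be a smooth solution of \eqref{qKdV} with finite maximal time $T^*$, whose values remain in a compact subset of $J$. Then $\|u(t)\|_{H^s}\to\infty$ as $t\to T^*$ for every $s>1$, and $u_x\notin L^6((0,T^*)\times\T)$.
\end{corollary}

\begin{remark}
We do not prove uniqueness for $1<s\le\frac32$. Nor do we reach $s=1$, so global regularity for \eqref{qKdV} is not settled here.
\end{remark}

The first step of the proof is to make the leading coefficient constant and to remove the second order term, by changing $x$, $t$ and $u$. Such transformations are classical for integrable equations \cite{CFA}, and related ones are used in \cite{BBM,GHM}. They lead to a semilinear equation with a nonlocal transport term. We show that the reduction is valid for every solution in $L^\infty_TH^s$, $s>\frac32$.

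For the reduced equation we use the energy method of Molinet and Vento \cite{MV}, which exploits the resonance relation together with the bound on $(\partial_t+\partial_x^3)u$ that every solution satisfies. As Molinet, Pilod and Vento \cite{MPV} do for the modified KdV equation, we combine it with modified energies and with Strichartz estimates on frequency dependent time intervals, a device due to Koch and Tzvetkov \cite{KT}. The cubic correction to the energy is the usual normal form for KdV (see \cite{BIT}). Since our nonlinearity is neither polynomial nor analytic, we replace multilinear expansions by a decomposition of an arbitrary smooth function of the solution (Lemma \ref{coef}).

Below $H^{3/2}$, the derivative of the new unknown solves an equation of modified KdV type in $H^{0+}$, whose cubic term has a rough variable coefficient. For constant coefficients, \textit{a priori} bounds at this level follow from a cancellation in the symmetrized energy flux; see \cite{CHT,MPV} on the line and Schippa \cite{Sc} on the circle. We express this cancellation by an identity in physical space (Lemma \ref{cube}), which accommodates the variable coefficient. The resulting quintic terms are controlled by the decoupling theorem of Bourgain and Demeter \cite{BD}.

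Section \ref{Snot} contains the notation and the Strichartz estimates, and Section \ref{Sred} the change of variables. Sections \ref{Stri} and \ref{Sen} are devoted to the trilinear and energy estimates. Theorem \ref{main} is proved in Section \ref{Smain}, and Theorem \ref{second} and Corollary \ref{cor} in Section \ref{Ssec}.

\section{Notation, function spaces and preliminary estimates}\label{Snot}

\subsection{Notation}
After the change of variables the space variable will be $y\in\T$. We write $\langle f\rangle$ for the mean of $f$, $\partial_y^{-1}f$ for the primitive of $f-\langle f\rangle$ with mean zero, and $\cL=\partial_t+\partial_y^3$. Space-time norms are taken on $[0,T]\times\T$ with $T\le1$, and $\|\cdot\|_p$ always denotes the norm of $L^p([0,T]\times\T)$.

The letters $K,L,M,N,m$ denote elements of $\{1,2,4,\dots\}$. Fix an even function $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Let $P_{\le N}$ have symbol $\chi(k/N)$, and set $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$, and $P_{>N}=1-P_{\le N}$. We abbreviate $f_N=P_Nf$ and $f_{\le N}=P_{\le N}f$. A function is \textit{localized at frequency} $N$ if its spatial spectrum lies in $\{1+|k|\sim N\}$. For such a function we put
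\[
[f]=\|f\|_{L^\infty_TL^2}+N^{-1}\|\cL f\|_2 .
\]

\subsection{Function spaces}
For $r>0$ we define
\begin{gather*}
\|f\|_{E^r}^2=\sum_NN^{2r}\|f_N\|_{L^\infty_TL^2}^2,\qquad
\|f\|_{B^r_p}^2=\sum_NN^{2r}\|f_N\|_p^2,\\
\|f\|_{Z^r}=\|f\|_{E^r}+\|\cL f\|_{L^\infty_TH^{r-1}} .
\end{gather*}
Then $E^r\subset L^\infty_TH^r\subset E^{r'}$ for $r'<r$, and $\sum_NN^{2r}[f_N]^2\lesssim\|f\|_{Z^r}^2$. The usual paraproduct decomposition gives
\begin{equation}\label{prod}
\|f_1f_2\|_{B^r_p}\lesssim\|f_1\|_{p_1}\|f_2\|_{B^r_{p_2}}+\|f_2\|_{p_3}\|f_1\|_{B^r_{p_4}},
\qquad \tfrac1p=\tfrac1{p_1}+\tfrac1{p_2}=\tfrac1{p_3}+\tfrac1{p_4}.
\end{equation}

If $\Phi\in C^\infty(\R^n)$ and $\z$ is a bounded function with values in $\R^n$, we use Meyer's decomposition
\begin{equation}\label{meyer}
\Phi(\z)=\Phi(\z_{\le1})+\sum_{L\ge2}\Phi_L\cdot\z_L,\qquad
\Phi_L=\int_0^1\nabla\Phi(\z_{\le L/2}+\theta\z_L)\,d\theta .
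\end{equation}
Since $\|\partial_y^j\Phi_L\|_\infty\lesssim L^j$, for every $j$ and every space $X=L^p_TL^q$ we have
\begin{equation}\label{comp}
\|P_K\Phi(\z)\|_X\lesssim K^{-j}+\sum_L\min(1,L/K)^j\|\z_L\|_X ,
\end{equation}
with a constant depending on $\|\z\|_\infty$. In particular $\|\Phi(\z)\|\lesssim1+\|\z\|$ in each of the spaces $H^r$, $E^r$ and $B^r_p$.

\subsection{Refined Strichartz estimates}

\begin{lemma}\label{str}
Let $f\in L^2(\T)$ be localized at frequency $N$, let $|I|\le N^{-1}$ and $\varepsilon>0$. Then
\[
\|e^{-t\partial_y^3}f\|_{L^4(I\times\T)}\lesssim N^{-\frac14}\|f\|_{L^2},\qquad
\|e^{-t\partial_y^3}f\|_{L^6(I\times\T)}\lesssim N^{-\frac16+\varepsilon}\|f\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Both bounds are known (cf.\ \cite{Bo,Sc}), and we recall the arguments. We may assume that $N\gg1$, that $I=[0,N^{-1}]$, and that $f=\sum\alpha_ke^{iky}$ has only positive frequencies.

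Let $\psi$ be a Schwartz function with $|\psi|\ge1$ on $[0,1]$ and Fourier support in $[-1,1]$. Put $\omega_n(k)=k^3+(n-k)^3=\frac{n^3}4+3n(k-\frac n2)^2$. By Plancherel's theorem,
\[
\|\psi(Nt)(e^{-t\partial_y^3}f)^2\|_{L^2(\R\times\T)}^2\lesssim\frac1N\sum_n\ \sum_{|\omega_n(k)-\omega_n(k')|\le2N}|\alpha_k\alpha_{n-k}\alpha_{k'}\alpha_{n-k'}| .
\]
Since $n\sim N$, each $k$ is paired with $O(1)$ values of $k'$. This gives the first bound.

The discrete restriction theorem \cite[Theorem 2.2]{BD} states the following in the plane. If the points $\xi$ are $\delta^{1/2}$-separated on a compact $C^2$ arc with positive curvature, then the normalized $L^6$ norm of $\sum\alpha_\xi e^{i\xi\cdot X}$ on any disc of radius $\gtrsim\delta^{-1}$ is $O(\delta^{-\varepsilon}\|\alpha\|_{\ell^2})$. Apply this with $\xi=(k/N,k^3/N^3)$, $\delta=N^{-2}$ and $X=(Ny,N^3t)$. The second bound follows by periodicity in $y$.
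\end{proof}

\begin{proposition}\label{ref}
If $f$ is localized at frequency $N$ and $\varepsilon>0$, then
\begin{equation}\label{ref1}
\|f\|_4+N^{-\varepsilon}\|f\|_6\lesssim\|f\|_{L^\infty_TL^2}+N^{-1}\|\cL f\|_{4/3}\lesssim[f].
\end{equation}
\end{proposition}

\begin{proof}
Divide $[0,T]$ into $O(N)$ intervals $I$ such that $|I|\le N^{-1}$ and $\|\cL f\|_{L^{4/3}(I\times\T)}\le N^{-3/4}\|\cL f\|_{4/3}$. On each of them we use Duhamel's formula, Lemma \ref{str}, the dual of its $L^4$ bound and the Christ-Kiselev lemma \cite{CK}. For $p=4$, and for $p=6$ with an extra factor $N^\varepsilon$, we obtain
\[
\|f\|_{L^p(I\times\T)}\lesssim N^{-\frac1p}\big(\|f\|_{L^\infty_TL^2}+N^{-\frac14}\|\cL f\|_{L^{4/3}(I\times\T)}\big).
\]
It remains to sum the $p$-th powers.
\end{proof}

\section{Reduction to a semilinear equation}\label{Sred}

Fix a compact interval $\cK'\subset J$. We modify the coefficients outside $\cK'$ so that they are defined for all $u\in\R$, with $a>0$ everywhere and $a=1$, $b=0$, $F=0$ for large $|u|$. This can be done while preserving \eqref{cubic}. We work with the modified equation, and return to the original one in Sections \ref{Smain} and \ref{Ssec}.

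\subsection{The change of variables}
Let $u$ be a smooth solution. Set
\[
\rho=a^{-1/3},\qquad\lambda=\rho'/\rho,\qquad D=\rho(u)^{-1}\partial_x .
\]
Substituting $\partial_x=\rho D$, we find
\begin{equation}\label{AD}
\cA(u)=D^3u+b_1(u)\,Du\,D^2u+F_1(u,Du),
\end{equation}
where $b_1=4\lambda+b\rho^3$ and $F_1(u,p)=F(u,\rho p)+(\rho^{-2}(\rho\rho')'+b\rho^2\rho')p^3$. With $2\mu=\lambda b_1-\lambda'$ and $S(u,p)=\lambda F_1(u,p)-\mu'p^3$, it follows that
\begin{equation}\label{flux}
\lambda\cA(u)=D\big(\lambda D^2u+\mu(Du)^2\big)+S(u,Du).
\end{equation}

Let $\ell(t)=\langle\rho(u(t))\rangle$, which stays in a fixed compact subset of $(0,\infty)$. Define a diffeomorphism $y=Y(t,x)$ of the circle by
\[
Y_x=\rho(u)/\ell,\qquad\langle Y-x\rangle=\nu(t),
\]
where $\nu$ is chosen below, and define $U$ by $U(t,Y(t,x))=u(t,x)$. Then $D=\ell^{-1}\partial_y$. Writing $\langle\cdot\rangle_y$ for the mean in $y$, we have
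\begin{equation}\label{ell}
\ell^{-1}=\langle\rho(U)^{-1}\rangle_y .
\end{equation}
Put
\[
\Theta=\lambda D^2U+\mu(DU)^2+\ell\,\partial_y^{-1}S,\qquad\text{so that}\qquad D\Theta=\lambda\cA-\langle S\rangle_y .
\]
From $\partial_t\rho(u)=-\rho\lambda\cA$ we deduce that $\ell'=-\ell\langle S\rangle_y$ and $\ell Y_{xt}=-\partial_x\Theta$. We choose
\begin{equation}\label{nu}
\nu(0)=0,\qquad\nu'=-\langle\Theta/\rho\rangle_y ,
\end{equation}
which gives $Y_t=-\Theta/\ell$. Since $\langle\rho^{-1}\lambda D^2U\rangle_y=-\langle(\lambda/\rho)'(DU)^2\rangle_y$, the right-hand side of \eqref{nu} is a continuous, translation invariant functional of $U\in C^1(\T)$. The chain rule now yields
\begin{equation}\label{Ueq}
U_t=-\cA+\Theta\,DU .
\end{equation}

The second order term in \eqref{Ueq} is $-(b_1-\lambda)DU\,D^2U$. To remove it, let $h$ solve $3h''=(b_1-\lambda)h'$ with $h'>0$. This function is affine near $\pm\infty$, so it is a diffeomorphism of $\R$. Then $w=h(U)$ satisfies
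\begin{equation}\label{w0}
w_t+D^3w+h'(U)F_1(U,DU)-(h'\mu+h''')(U)(DU)^3-w_y\,\partial_y^{-1}S=0 .
\end{equation}
Finally we take $\int_0^t\ell^{-3}$ as the time variable, and still call it $t$. With
\[
v=w_y,\qquad\z=(w,v,\ell),
\]
we arrive at
\begin{equation}\label{W}
\cL w+\cN=0,\qquad\cN=g(\z)+v\,\partial_y^{-1}q(\z),\qquad\ell'=\ell\,\langle q(\z)\rangle .
\end{equation}
Here $g$ and $q=-\ell^3S$ are smooth functions, which we may regard as defined on $\R^3$, and $\ell$ is the functional of $w$ given by \eqref{ell}. Under \eqref{cubic},
\begin{equation}\label{Ncubic}
\cN=\beta(w)v^3+\kappa v,\qquad
\kappa=\ell^2\beta_1(w)+\partial_y^{-1}\big(\gamma(w)v^3+\ell^2\gamma_1(w)v\big),
\end{equation}
with $\beta,\beta_1,\gamma,\gamma_1\in C_c^\infty(\R)$.

\subsection{Equivalence of the two problems}
For $s>1$, the $H^{s+1}$ diffeomorphisms of $\T$ form a topological group, which acts continuously on $H^s$ by composition. Inversion and composition preserve boundedness when the derivatives of the diffeomorphisms are bounded below (see \cite{IKT}).

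We can recover $u$ from $w$. Indeed, $w$ determines $U$, $\ell$, the original time and $\nu$, and then $X=Y^{-1}$ is given by
\begin{equation}\label{X}
X_y=\ell/\rho(U),\qquad\langle X-y\rangle=-\nu .
\end{equation}
It follows that $u_0\mapsto w(0)$ and its inverse are continuous and bounded on bounded sets of $H^s$ for $s>1$, and that bounds for $\|u(t)\|_{H^s}$ and $\|w(t)\|_{H^s}$ are equivalent. For $s>\frac32$, the map $w\mapsto u$ is continuous for the topology of $C_tH^s$.

\begin{lemma}\label{equiv}
{\rm(a)} If $w$ is a smooth solution of $\cL w+\cN=0$, with $\ell$ defined by \eqref{ell}, then \eqref{W} holds and the associated function $u$ solves \eqref{Q}.

{\rm(b)} If $s>\frac32$ and $u\in L^\infty_TH^s$ solves \eqref{Q}, then $w$ belongs to $L^\infty_tH^s$ and solves \eqref{W}.
\end{lemma}

\begin{proof}
(a) In the original time, $U$ solves \eqref{Ueq}, where $\cA$ is given by \eqref{AD}. By \eqref{flux},
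\[
\partial_t\rho^{-1}=D(\Theta/\rho)+\langle S\rangle_y\,\rho^{-1}.
\]
Taking the mean gives $\ell'=-\ell\langle S\rangle_y$, and therefore $\partial_t(\ell/\rho)=\partial_y(\Theta/\rho)$. With \eqref{nu} and \eqref{X} this shows that $X_t=\Theta/\rho$. Hence $u_t=U_t-X_t\,\rho DU=-\cA$.

(b) Fix $\frac32<s'<\min(s,2)$ and let $u^\varepsilon$ be a mollification of $u$ in $x$. The map $\cA:H^{s'}\to H^{s'-3}$ is continuous and $u\in C_TH^{s'}$. Thus
\[
u^\varepsilon_t+\cA(u^\varepsilon)=R^\varepsilon,\qquad R^\varepsilon\to0\ \text{ in }C_TH^{s'-3}.
\]
We repeat the computation above for $u^\varepsilon$, keeping the definition \eqref{nu}. The equation for $\ell^\varepsilon$ acquires the term $\langle\rho'(u^\varepsilon)R^\varepsilon\rangle$, which tends to $0$ uniformly. Moreover $Y^\varepsilon_t=-\Theta^\varepsilon/\ell^\varepsilon+\vartheta^\varepsilon$, where $\vartheta^\varepsilon$ has mean zero in $x$ and
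\[
\ell^\varepsilon\partial_x\vartheta^\varepsilon=\rho'(u^\varepsilon)R^\varepsilon-\langle\rho'(u^\varepsilon)R^\varepsilon\rangle Y^\varepsilon_x .
\]
Since $2s'>3$, multiplication by an $H^{s'}$ function is bounded on $H^{s'-3}$. Therefore $\vartheta^\varepsilon\to0$ in $C_TH^{s'-2}$.

The function $w^\varepsilon$ solves \eqref{w0} with an error whose pairing with a test function $\varphi(y)$ equals
\[
\int_\T\big(R^\varepsilon Y^\varepsilon_x-\vartheta^\varepsilon u^\varepsilon_x\big)\,h'(u^\varepsilon)\,\varphi(Y^\varepsilon)\,dx .
\]
The factor multiplying $R^\varepsilon$ is bounded in $H^{s'}\subset H^{3-s'}$, and the factor multiplying $\vartheta^\varepsilon$ is bounded in $H^{s'-1}\subset H^{2-s'}$. So the error tends to $0$. As $w^\varepsilon\to w$ in $C_TC^1$, we may pass to the limit in \eqref{w0} and in the equation for $\ell$. The change of time is of class $C^1$, and \eqref{W} follows.
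\end{proof}

Differentiating \eqref{W}, we get
\begin{equation}\label{veq}
\cL v+\big(\partial_vg(\z)+\partial_y^{-1}q(\z)\big)v_y=-v\big(\partial_wg(\z)+q(\z)-\langle q(\z)\rangle\big).
\end{equation}
This is the Airy equation with a real transport term and a tame source, so the classical energy method \cite{BS} applies. Every $w_0\in H^\infty(\T)$ gives rise to a smooth solution of \eqref{W}, which continues as long as its $H^3$ norm remains bounded.

\section{Trilinear estimates}\label{Stri}

In this section and the next, $\frac12<\sigma<1$ and $r\ge\sigma$. We consider real coefficients of the form
\begin{equation}\label{V}
V=\Phi(\z)+\partial_y^{-1}\Psi(\z),\qquad\Phi,\Psi\in C^\infty(\R^n),
\end{equation}
where $\z$ is now any $\R^n$-valued function in $Z^r$ with $\|\z\|_{Z^\sigma}\le\Lambda$. Implicit constants may depend on $\Lambda$.

The next lemma says that each dyadic piece of $V$ is close to an approximate solution of the Airy equation.

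\begin{lemma}\label{coef}
There is a sequence $(e_K)$ with $\|e\|_{\ell^2}\lesssim1+\|\z\|_{Z^r}$ and the following property. For all $m\le K$ one can write $V_K=V^\flat+V^\sharp$, with both terms localized at frequency $K$, so that
\begin{gather}
\|V_K\|_{L^\infty_TL^2}+\|V^\flat\|_{L^\infty_TL^2}\lesssim e_KK^{-r},\label{coef1}\\
\|V^\sharp\|_2+(mK^2)^{-1}\|\cL V^\flat\|_2\lesssim e_KK^{-r}m^{-\sigma}.\label{coef2}
\end{gather}
\end{lemma}

\begin{proof}
The operator $\partial_y^{-1}$ is bounded on $L^2$ and commutes with $\cL$, so it suffices to treat $V=\Phi(\z)$. Set
\[
e_K=K^{-1}+\sum_L\min(L/K,K/L)^{\frac12}L^r[\z_L].
\]
The bound for $V_K$ follows from \eqref{comp}. If $K<32$ we take $V^\flat=0$. Otherwise we define
\[
V^\flat=P_K(c\cdot\tilde\z),\qquad c=\nabla\Phi(\z_{\le m}),\qquad\tilde\z=\sum_{K/8\le L\le8K}\z_L .
\]
Then \eqref{coef1} is clear.

By Proposition \ref{ref}, $\|\z_L\|_4\lesssim[\z_L]\lesssim L^{-\sigma}$. Since $\sigma<1$, this gives $\|\partial_y^j\z_{\le L}\|_4\lesssim L^{j-\sigma}$ for $j\ge1$. In the chain rule we place one factor in $L^4$ and the others in $L^\infty$, and obtain for $j\ge1$
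\begin{equation}\label{chain}
\|\partial_y^j\Phi_L\|_4\lesssim L^{j-\sigma},\qquad\|\partial_y^jc\|_4\lesssim m^{j-\sigma},\qquad\|\partial_tc\|_4\lesssim m^{3-\sigma}.
\end{equation}
For the last bound we wrote $\partial_t\z_{\le m}=\cL\z_{\le m}-\partial_y^3\z_{\le m}$ and used Bernstein's inequality. The identity
\begin{equation}\label{leibniz}
\cL(cf)=c\,\cL f+(\cL c)f+3\partial_y(c_yf_y)
\end{equation}
now gives
\[
\|\cL V^\flat\|_2\lesssim\|\cL\tilde\z\|_2+K^2m^{1-\sigma}\|\tilde\z\|_4\lesssim K^2m^{1-\sigma}e_KK^{-r}.
\]

To estimate $V^\sharp=V_K-V^\flat$ we use \eqref{meyer}. Fix $j\ge r+2$. The term $P_K\Phi(\z_{\le1})$ is $O(K^{-j})$. If $K/8\le L\le8K$, then
\[
\|(\Phi_L-c)\cdot\z_L\|_2\lesssim\sum_{M\ge m/8}\|\z_M\|_4\,\|\z_L\|_4\lesssim m^{-\sigma}[\z_L].
\]
For the other values of $L$, only frequencies $\gtrsim\max(K,L)$ of $\Phi_L$ contribute to $P_K(\Phi_L\cdot\z_L)$. Hence, by \eqref{chain},
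\[
\|P_K(\Phi_L\cdot\z_L)\|_2\lesssim\min(1,L/K)^jL^{-\sigma}[\z_L].
\]
The sum of these terms is $O(e_KK^{-r-\sigma})$, and \eqref{coef2} follows.
\end{proof}

\begin{proposition}\label{tri}
Let $f_1$ and $f_2$ be localized at frequencies $M$ and $N$, and let $m=\min(K,M,N)$. Then, for $0\le t\le T$,
\begin{equation}\label{tri1}
\Big|\int_0^t\!\!\int_\T V_Kf_1f_2\Big|\lesssim e_KK^{-r}\min\big(Tm^{\frac12},m^{-\sigma}\big)[f_1][f_2].
\end{equation}
The same bound holds with $V_K$ replaced by any translate in $y$ of $K^{-1}\partial_yV_K$.
\end{proposition}

Note that, by the case $r=\sigma$, we may always replace $e_KK^{-r}$ by $K^{-\sigma}$.

\begin{proof}
The bound with $Tm^{1/2}$ follows from \eqref{coef1} and Bernstein's inequality. For the other bound we may thus assume $m\gg1$, so that all three functions have mean zero. Let $n=\max(K,M,N)$. The integral vanishes unless $KMN\sim mn^2$.

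Decompose $V_K$ by Lemma \ref{coef} with this value of $m$. The contribution of $V^\sharp$ is at most $\|V^\sharp\|_2\|f_1\|_4\|f_2\|_4$, which is acceptable by \eqref{coef2} and \eqref{ref1}.

For $f_0=V^\flat$ we use the correction $\mathcal M(f_0,f_1,f_2)=\int_\T\prod_j\partial_y^{-1}f_j$. Since $k_0^3+k_1^3+k_2^3=3k_0k_1k_2$ when $k_0+k_1+k_2=0$,
\[
3\int_\T f_0f_1f_2=-\frac d{dt}\mathcal M(f_0,f_1,f_2)+\mathcal M(\cL f_0,f_1,f_2)+\mathcal M(f_0,\cL f_1,f_2)+\mathcal M(f_0,f_1,\cL f_2).
\]
We integrate in time. The term containing $\cL f_0$ is bounded by
\[
(mn^2)^{-1}\|\cL V^\flat\|_2\|f_1\|_4\|f_2\|_4\lesssim e_KK^{-r}m^{-\sigma}[f_1][f_2].
\]
By Bernstein's inequality, the boundary terms and the two remaining terms are bounded by
\[
(mn^2)^{-1}m^{\frac12}\,n\,\|V^\flat\|_{L^\infty_TL^2}[f_1][f_2]\lesssim e_KK^{-r}m^{-\frac32}[f_1][f_2].
\]
This proves \eqref{tri1}. The last assertion holds because \eqref{coef1} and \eqref{coef2} are preserved by translations and by $K^{-1}\partial_y$.
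\end{proof}

\section{Energy estimates}\label{Sen}

From now on $C_r$ denotes a constant that depends only on $r$.

\subsection{The linear equation}

\begin{proposition}\label{lin}
Let $V$ be as in \eqref{V}, and let $\zeta\in Z^r$ be a real solution of $\cL\zeta+V\zeta_y=G$. There is $\delta=\delta(\sigma)>0$ such that
\[
\|\zeta\|_{E^r}^2-C_r\|\zeta(0)\|_{H^r}^2\lesssim T^{2\delta}\|\zeta\|_{Z^r}\Big(\|\zeta\|_{Z^r}+\|\z\|_{Z^r}\|\zeta\|_{Z^\sigma}+\|G\|_{L^\infty_TH^r}\Big).
\]
\end{proposition}

\begin{proof}
Each $\zeta_N$ is Lipschitz in time, and
\[
\|\zeta_N(t)\|_{L^2}^2=\|\zeta_N(0)\|_{L^2}^2+2\int_0^t\!\!\int_\T G_N\zeta_N-2\sum_K\int_0^t\!\!\int_\T P_N(V_K\zeta_y)\,\zeta_N .
\]
We multiply by $N^{2r}$, take the supremum in $t$ and sum in $N$. The contribution of $G$ is $O(T\|G\|_{L^\infty_TH^r}\|\zeta\|_{E^r})$. To treat the last term, set
\[
d_N=N^r[\zeta_N],\qquad\omega(m)=m^{1-\sigma}\min\big(Tm^{\frac12},m^{-\sigma}\big).
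\]
Since $\sigma>\frac12$, we have $\sum_m\omega(m)\lesssim T^{2\delta}$ for some $\delta\in(0,\frac12]$.

\medskip\noindent\textit{The case $K\le N/16$.} Let $\tilde\zeta=\sum_{N/4\le M\le4N}\zeta_M$. Then
\[
\int_\T P_N(V_K\zeta_y)\zeta_N=-\frac12\int_\T\partial_yV_K\,\zeta_N^2+\int_\T\big(P_N(V_K\tilde\zeta_y)-V_KP_N\tilde\zeta_y\big)\zeta_N .
\]
If $p_N$ is the convolution kernel of $P_N$ on $\R$, the commutator equals
\[
-\int_\R\int_0^1z\,p_N(z)\,\partial_yV_K(y-\theta z)\,\tilde\zeta_y(y-z)\,d\theta\,dz ,
\]
and $\int|zp_N(z)|\,dz\lesssim N^{-1}$. We apply Proposition \ref{tri} with the factor $K^{-\sigma}$. The weighted contribution is $O(\omega(K)\sum_{M\sim N}d_M^2)$, and its sum over $K$ and $N$ is $O(T^{2\delta}\|\zeta\|_{Z^r}^2)$.

\medskip
When $K>N/16$ we also decompose $\zeta_y=\sum_M\partial_y\zeta_M$.

\medskip\noindent\textit{The case $K>N/16$, $M\le N$.} Here $K\sim N$ and $m\sim M$. By \eqref{tri1}, the weighted contribution is bounded by
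\[
\omega(M)\,M^\sigma[\zeta_M]\,e_K\,d_N .
\]
Its sum is $O\big(T^{2\delta}\|\zeta\|_{Z^\sigma}(1+\|\z\|_{Z^r})\|\zeta\|_{Z^r}\big)$.

\medskip\noindent\textit{The case $K>N/16$, $M>N$.} Here $K\sim M$ and $m\sim N$. Using again the factor $K^{-\sigma}$, we get the bound
\[
\omega(N)\,(N/M)^{r+\sigma-1}d_M\,d_N .
\]
As $r+\sigma>1$, its sum is $O(T^{2\delta}\|\zeta\|_{Z^r}^2)$.
\end{proof}

\subsection{Estimates for solutions and for their differences}

\begin{proposition}\label{nl}
For every $\Lambda$ there is $T_0=T_0(\Lambda,\sigma,r)>0$ such that the following holds for $T\le T_0$.

{\rm(a)} A smooth solution of \eqref{W} with $\|w\|_{E^{\sigma+1}}\le\Lambda$ satisfies
\[
\|w\|_{E^{r+1}}\le C_r\big(1+\|w(0)\|_{H^{r+1}}\big).
\]

{\rm(b)} Two solutions of \eqref{W} with $\|w^{(i)}\|_{E^{\sigma+1}}\le\Lambda$, not necessarily smooth, satisfy
\[
\|w^{(1)}-w^{(2)}\|_{E^\sigma}\le C_\sigma\|w^{(1)}(0)-w^{(2)}(0)\|_{H^\sigma}.
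\]
\end{proposition}

\begin{proof}
By \eqref{comp} and the product rule, $\cN$ and the right-hand side of \eqref{veq} are $O(1+\|w\|_{H^{r+1}})$ in $H^r$. Also $|\ell'|\lesssim1$. Hence $\z=(w,v,\ell)$ satisfies
\[
\|\z\|_{Z^\sigma}\lesssim1,\qquad\|\z\|_{Z^r}\lesssim1+\|w\|_{E^{r+1}} .
\]
We apply Proposition \ref{lin} to \eqref{veq}, and note that $|\frac d{dt}\langle w\rangle|\lesssim1$. This gives
\[
\|w\|_{E^{r+1}}\le C_r\|w(0)\|_{H^{r+1}}+C(\Lambda)T^\delta\big(1+\|w\|_{E^{r+1}}\big),
\]
which proves (a).

For (b), let $\zeta=w^{(1)}-w^{(2)}$ and $l=\ell^{(1)}-\ell^{(2)}$. By \eqref{ell}, $|l|\lesssim\|\zeta\|_{L^2}$. Write
\[
g(\z^{(1)})-g(\z^{(2)})=g_0\zeta+g_1\zeta_y+g_2l,
\]
where the $g_i$ are smooth functions of $(\z^{(1)},\z^{(2)})$, and define $q_0,q_1,q_2$ in the same way. Then $\cL\zeta+V\zeta_y=G$ with
\[
V=g_1+\partial_y^{-1}q(\z^{(1)}),\qquad G=-g_0\zeta-g_2l-v^{(2)}\partial_y^{-1}(q_0\zeta+q_1\zeta_y+q_2l).
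\]
Since $\sigma>\frac12$, multiplication by an $H^\sigma$ function is bounded on $H^\sigma$ and on $H^{\sigma-1}$. Thus $\|G\|_{H^\sigma}+\|V\zeta_y\|_{H^{\sigma-1}}\lesssim\|\zeta\|_{H^\sigma}$, and in particular $\|\zeta\|_{Z^\sigma}\lesssim\|\zeta\|_{E^\sigma}$. Now (b) follows from Proposition \ref{lin} with $r=\sigma$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{Smain}

Fix $s>\frac32$ and $\frac12<\sigma<\min(1,s-1)$.

\subsection{Existence and continuity}\label{Sex}
In Section \ref{Sred} we choose $\cK'$ with $\cK$ in its interior. Let $w_0\in H^s$ be the datum corresponding to $u_0$, and let $w^N$ be the smooth solution of \eqref{W} with datum $P_{\le N}w_0$.

For a smooth solution, the $E^{\sigma+1}$ norm on $[0,T]$ is continuous in $T$. So Proposition \ref{nl}(a) with $r=\sigma$ and a continuity argument bound $\|w^N\|_{E^{\sigma+1}}$ up to a time $T$ that depends only on $s$, $R$ and $\cK$. Applying the same proposition with larger $r$ on finitely many subintervals, we see that $w^N$ exists on $[0,T]$ and that
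\[
\|w^N\|_{E^{s+1}}\lesssim1+\|P_{\le N}w_0\|_{H^{s+1}} .
\]

We conclude by the Bona-Smith argument \cite{BS}, written with frequency envelopes. The sequence
\[
\alpha_N=N^{-1}+\sum_M\min(M/N,N/M)^{\frac12}M^s\|P_Mw_0\|_{L^2}
\]
is square summable. The last estimate and Proposition \ref{nl}(b) give
\[
\|w^{2N}-w^N\|_{E^{s+1}}\lesssim N\alpha_N,\qquad\|w^{2N}-w^N\|_{E^\sigma}\lesssim N^{\sigma-s}\alpha_N .
\]
Therefore $M^s\|P_M(w^{2N}-w^N)\|_{L^\infty_TL^2}\lesssim\min(M/N,N/M)\,\alpha_N$. It follows that $w^N$ converges in $C([0,T];H^s)$ to a function $w$, and that
\[
\|w-w^N\|_{L^\infty_TH^s}^2\lesssim\sum_{M\ge N}\alpha_M^2 .
\]
The right-hand side tends to $0$ uniformly for $w_0$ in a compact subset of $H^s$. For fixed $N$, the map $w_0\mapsto w^N$ is continuous into $C([0,T];H^s)$, by Proposition \ref{nl}(b) and interpolation. Hence so is $w_0\mapsto w$.

By Lemma \ref{equiv}(a) and the continuity of $w\mapsto u$, we obtain a solution $u\in C_tH^s$ of the modified equation, depending continuously on $u_0$. Its time of existence is comparable to $T$, since $\ell\sim1$.

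Finally, $w$ is bounded in $L^\infty_TH^1$ and $w_t$ is bounded in $L^2_TH^{-2}$. By interpolation, $\|w(t)-w_0\|_{L^\infty}$ is bounded by a positive power of $t$. The range of $u$ is the image of the range of $w$ under $h^{-1}$. After decreasing $T$, the function $u$ thus takes its values in $\cK'$ and solves the original equation.

\subsection{Uniqueness}
Consider two solutions in $L^\infty(0,T';H^s)$ with the same datum, and choose $\cK'$ containing both ranges. By Lemma \ref{equiv}(b) they give two solutions of \eqref{W} in $L^\infty_tH^s\subset E^{\sigma+1}$ with the same datum. These coincide, by Proposition \ref{nl}(b) applied on successive short intervals. Since $w$ determines the original time and the function $u$, the two solutions of \eqref{Q} are equal. \qed

\section{\textit{A priori} estimates in $H^s$ for $s>1$}\label{Ssec}

We now assume \eqref{cubic}, so that $\cL v=-\partial_y\cN$ with $\cN$ given by \eqref{Ncubic}. Let $w$ be a smooth solution on $[0,T]$ with $\|w\|_{L^\infty_TH^1}\le\Lambda$. Fix $r>0$, let $\varepsilon=\min(\frac r2,\frac14)$, and set
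\[
\eta=T^{\frac16}+\|v\|_6,\qquad\Gamma=1+\|v\|_{E^r}+\|v\|_{B^r_4}.
\]
We assume $\eta\le1$. Implicit constants may depend on $\Lambda$ and $r$.

\subsection{Estimates for the Strichartz norms}

\begin{lemma}\label{Nest}
We have
\begin{align}
\|\kappa_y\|_2+\|\kappa\|_{L^2_TL^\infty}+\|\cN\|_2&\lesssim\eta^3,\label{N1}\\
\|\kappa\|_{B^{r+1}_{12/7}}+\|\cN\|_{B^r_{4/3}}&\lesssim\eta^2\Gamma,\label{N2}\\
\|\beta(w)\|_{B^{r+1}_4}+\|v\|_{B^{r-\varepsilon}_6}+\|\cN\|_{B^{r-\varepsilon}_2}&\lesssim\Gamma.\label{N3}
\end{align}
If $\eta$ is small enough, depending on $\Lambda$ and $r$, then $\Gamma\lesssim1+\|v\|_{E^r}$.
\end{lemma}

\begin{proof}
The function $\kappa_y$ is a sum of terms $\varphi(w)v^3$ and $\ell^2\varphi(w)v$, with $\varphi\in C_c^\infty$, and of their means. So \eqref{N1} follows from H\"older's inequality, where we use $\|\kappa v\|_2\le\|\kappa\|_{L^2_TL^\infty}\|v\|_{L^\infty_TL^2}$.

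By \eqref{comp} and Bernstein's inequality, $\|\varphi(w)\|_{B^{r+1}_4}+\|\varphi(w)\|_{B^r_\infty}\lesssim\Gamma$. Then \eqref{prod} gives
\[
\|\varphi(w)v^3\|_{B^r_{12/7}}\lesssim\|v\|_6^2\,\Gamma,\qquad
\|\varphi(w)v\|_{B^r_{12/7}}\lesssim T^{\frac13}\|\varphi(w)v\|_{B^r_4}\lesssim\eta^2\Gamma .
\]
This proves the bound for $\kappa$ in \eqref{N2}. The bound for $\cN$ follows, because
\[
\|\kappa v\|_{B^r_{4/3}}\lesssim\|\kappa\|_2\|v\|_{B^r_4}+\|v\|_6\|\kappa\|_{B^r_{12/7}} .
\]

Proposition \ref{ref} now yields
\[
\|v\|_{B^r_4}+\|v\|_{B^{r-\varepsilon}_6}\lesssim\|v\|_{E^r}+\eta^2\Gamma .
\]
This gives the last assertion and the bound for $v$ in \eqref{N3}. Using \eqref{prod} again, $\beta(w)v^3$ and $\kappa_y$ are $O(\Gamma)$ in $B^{r-\varepsilon}_2=L^2_TH^{r-\varepsilon}$. The same holds for $\kappa v$, since
\[
\|\kappa v\|_{H^{r-\varepsilon}}\lesssim\|\kappa\|_{L^\infty}\|v\|_{H^{r-\varepsilon}}+\|v\|_{L^2}\|\kappa\|_{H^{r+1-\varepsilon}} .\qedhere
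\]
\end{proof}

\subsection{Definition of the modified energy}
For $z>0$ and $\theta\in\R^3$ we define
\begin{align*}
\mathcal F_z(f_1,\dots,f_4)&=\sum_{j=1}^4\int_\T\big(f_j(y+z)-f_j(y-z)\big)\prod_{i\ne j}f_i(y)\,dy,\\
\mathcal T(\theta)&=\int_\T f_1(y+\theta_2+\theta_3)f_2(y+\theta_1+\theta_3)f_3(y+\theta_1+\theta_2)f_4(y)\,dy,\\
\mathcal M_z(f_1,\dots,f_4)&=\int_{[-z/2,z/2]^3}\mathcal T(\theta)\,d\theta .
\end{align*}
The main part of the flux of $\|v_N\|_{L^2}^2$ will be an average of the forms $\mathcal F_z$. The correction to this energy will be the same average of the forms $\mathcal M_z$.

\begin{lemma}\label{cube}
For smooth functions $f_j$ of $(t,y)$,
\begin{equation}\label{cube1}
3\mathcal F_z(f_1,\dots,f_4)=-\frac d{dt}\mathcal M_z(f_1,\dots,f_4)+\sum_{j=1}^4\mathcal M_z(\dots,\cL f_j,\dots).
\end{equation}
Moreover, if $\sum1/p_i=1$ and $j\in\{1,2,3\}$, then
\begin{gather}
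|\mathcal M_z(f_1,\dots,f_4)|+z\,|\mathcal M_z(\dots,\partial_yf_j,\dots)|\lesssim z^3\prod_i\|f_i\|_{L^{p_i}(\T)},\label{cube2}\\
|\mathcal M_z(f_1,\dots,f_4)|\lesssim z^2(1+z)\prod_i\|f_i\|_{L^2(\T)}.\label{cube3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\partial_j$ denote differentiation of the factor $f_j$ in $\mathcal T$. Then $\partial_1+\dots+\partial_4=0$, and
\[
\partial_{\theta_1}=\partial_2+\partial_3,\qquad\partial_{\theta_2}=\partial_1+\partial_3,\qquad\partial_{\theta_3}=\partial_1+\partial_2 .
\]
Hence $\sum_j\partial_j^3=-3\partial_{\theta_1}\partial_{\theta_2}\partial_{\theta_3}$. The integral of $\partial_{\theta_1}\partial_{\theta_2}\partial_{\theta_3}\mathcal T$ over the cube is the alternating sum of the values of $\mathcal T$ at the vertices. At each vertex, after a translation in $y$, exactly one factor is shifted. The shift is $-z$ at the four vertices with sign $+$, and $+z$ at the other four. The alternating sum is therefore $-\mathcal F_z$, and \eqref{cube1} follows.

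The first bound in \eqref{cube2} is H\"older's inequality. For the second one, each $\partial_j$ is a linear combination of the $\partial_{\theta_i}$, so the integral reduces to integrals over the faces of the cube. To prove \eqref{cube3}, we integrate first in $\theta_1$, which involves only $f_2$ and $f_3$, and then in $y$. Each time we use the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Energy estimates}

\begin{proposition}\label{low}
There is $\eta_0=\eta_0(\Lambda,r)>0$ such that, if $\eta\le\eta_0$, then
\[
\|w\|_{E^{r+1}}\le C_r\big(1+\|w(0)\|_{H^{r+1}}\big).
\]
\end{proposition}

\begin{proof}
We have $\|v_N(t)\|_{L^2}^2=\|v_N(0)\|_{L^2}^2+2I_N(t)$, where
\[
I_N(t)=\int_0^t\!\!\int_\T\cN\,\partial_yP_N^2v .
\]
By \eqref{N2},
\begin{equation}\label{crude}
N^{2r}|I_N|\lesssim N\eta^2\Gamma^2 .
\end{equation}
We claim that there is a sequence $(d_N)$ with $\|d\|_{\ell^2}\lesssim\Gamma$ such that, for $N\ge64$,
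\begin{equation}\label{claim}
N^{2r}|I_N|\lesssim\eta^3d_N^2+N^{-\frac12}\Gamma^2 .
\end{equation}
Assume this for the moment. We use \eqref{crude} for $N\le64\eta^{-4/3}$ and \eqref{claim} for larger $N$, and find
\[
\|v\|_{E^r}^2\le C_r\|v(0)\|_{H^r}^2+C(\Lambda)\eta^{\frac23}\Gamma^2 .
\]
By \eqref{N1}, the mean of $w$ changes by $O(\eta^3)$. Since $\Gamma\lesssim1+\|v\|_{E^r}$, the proposition follows.

To prove \eqref{claim}, write $f^{lo}=P_{\le N/64}f$ and $f^{hi}=f-f^{lo}$, and set
\[
d_N=N^r\sum_{M>N/64}\Big(\|v_M\|_{L^\infty_TL^2}+\|v_M\|_4+N\|P_M\beta(w)\|_4+\eta^{-2}N\|\kappa_M\|_{12/7}\Big).
\]
By Lemma \ref{Nest} and since $r>\varepsilon$, we have $\|d\|_{\ell^2}\lesssim\Gamma$ and
\begin{equation}\label{tails}
\sum_{M>N/64}\big(\|v_M\|_6+\|P_M\cN\|_2\big)\lesssim N^{\varepsilon-r}\Gamma .
\end{equation}
We also write $\partial_yP_N^2f(y)=\int_\R k_N(z)f(y+z)\,dz$. The kernel $k_N$ is odd, and
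\begin{equation}\label{kernel}
\int_\R|z|^j|k_N(z)|\,dz\lesssim N^{1-j}.
\end{equation}

\medskip\noindent\textit{Contribution of $\kappa v$.} The part involving $\kappa^{hi}$ is bounded by
\[
N\|\kappa^{hi}\|_{12/7}\|v\|_6\|v_N\|_4\lesssim\eta^3N^{-2r}d_N^2 .
\]
In the part involving $\kappa^{lo}$, both factors $v$ may be replaced by $v^{hi}$. As $k_N$ is odd, the space integral equals
\[
\frac12\int_\R\int_\T k_N(z)\big(\kappa^{lo}(y)-\kappa^{lo}(y+z)\big)v^{hi}(y)v^{hi}(y+z)\,dy\,dz .
\]
Its time integral is $O(\|\kappa_y\|_2\|v^{hi}\|_4^2)=O(\eta^3N^{-2r}d_N^2)$.

\medskip\noindent\textit{Contribution of $\beta(w)^{hi}v^3$.} It is bounded by
\[
N\|\beta(w)^{hi}\|_4\|v\|_6^3\|v_N\|_4\lesssim\eta^3N^{-2r}d_N^2 .
\]

\medskip\noindent\textit{Contribution of $cv^3$, where $c=\beta(w)^{lo}$.} The space integral is $\frac14\mathcal Q(v,v,v,v)$, where $\mathcal Q$ is the symmetric form
\[
\mathcal Q(f_1,\dots,f_4)=\sum_{j=1}^4\int_\T c\,(\partial_yP_N^2f_j)\prod_{i\ne j}f_i .
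\]
Split $v=v^{lo}+v^{mid}+v^{top}$, with $v^{top}=P_{>2N}v$. A term in the expansion of $\mathcal Q$ vanishes unless one argument is $v^{mid}$ and another one is different from $v^{lo}$. So we may assume that $f_4=v^{mid}$, that $f_1\in\{v^{mid},v^{top}\}$, and that $f_2,f_3$ are any of the three pieces. Then
\begin{equation}\label{fbounds}
\begin{gathered}
\|f_j\|_4+\|f_j\|_{L^\infty_TL^2}\lesssim N^{-r}d_N,\qquad\|f_j\|_6\lesssim N^{\varepsilon-r}\Gamma\qquad(j=1,4),\\
\|f_2\|_6+\|f_3\|_6+\|c_y\|_6\lesssim\eta .
\end{gathered}
\end{equation}

We compare $\mathcal Q(f_1,\dots,f_4)$ with
\begin{equation}\label{mainterm}
\int_0^\infty k_N(z)\,\mathcal F_z(f_1,f_2,f_3,cf_4)\,dz .
\end{equation}
They differ only in the term $j=4$, where $c(y)$ is replaced by $c(y\pm z)$. By \eqref{kernel}, the time integral of the difference is bounded by
\begin{equation}\label{quintic}
\|c_y\|_6\|f_2\|_6\|f_3\|_6\|f_1\|_4\|f_4\|_4\lesssim\eta^3N^{-2r}d_N^2 .
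\end{equation}

We now insert \eqref{cube1} in \eqref{mainterm} and integrate in time. By \eqref{cube3} and \eqref{kernel}, the boundary terms are $O(N^{-1-2r}\Gamma^2)$.

For $j\le3$ we have $\cL f_j=-\partial_y\cN_j$, where $\cN_j$ is the corresponding frequency piece of $\cN$. By \eqref{cube2} and \eqref{kernel}, the term containing $\cL f_j$ is bounded by
\[
N^{-1}\|\cN_j\|_2\prod_{i\ne j}\|f_i\|_6\lesssim N^{-1+2\varepsilon-2r}\Gamma^2 .
\]
Here we used \eqref{fbounds}, together with \eqref{tails} if $j=1$ and \eqref{N1} if $j=2,3$.

It remains to treat the term containing $\cL(cf_4)$, for which \eqref{cube2} and \eqref{kernel} provide a factor $N^{-2}$. We use \eqref{leibniz}. Both $c$ and $f_4$ have frequencies $O(N)$, so
\[
\|\partial_y(c_y\partial_yf_4)\|_{12/5}\lesssim N^2\|c_y\|_6\|f_4\|_4 ,
\]
and this part is bounded as in \eqref{quintic}. Next, \eqref{W} gives
\[
\cL\beta(w)=\tfrac32\partial_y\big(\beta''(w)v^2\big)-\tfrac12\beta'''(w)v^3-\beta'(w)\cN .
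\]
By Bernstein's inequality,
\begin{align*}
\|c\,\cL f_4+(\cL c)f_4\|_2&\lesssim\|\cL f_4\|_2+N\|v^2\|_3\|f_4\|_6+N^{\frac12}\big(\|v^3\|_2+\|\cN\|_2\big)\|f_4\|_{L^\infty_TL^2}\\
&\lesssim N^{1+\varepsilon-r}\Gamma .
\end{align*}
Placing $f_1,f_2,f_3$ in $L^6$, we see that this part contributes $O(N^{-1+2\varepsilon-2r}\Gamma^2)$. Since $\varepsilon\le\frac14$, the proof of \eqref{claim} is complete.
\end{proof}

\subsection{Proof of Theorem \ref{second}}
Let $r=s-1$, and define $\cK'$, $w_0$ and $w^N$ as in Section \ref{Sex}. Write $w$ for any of the $w^N$. Choose $\Lambda_0\ge2C_r(1+\|w(0)\|_{H^s})$, depending only on $(s,R,\cK)$, and let $\Lambda$ bound the $L^\infty_TH^1$ norm on the ball of radius $\Lambda_0$ in $E^s$.

Suppose that $\|w\|_{E^s}\le\Lambda_0$ and $\eta\le\eta_0(\Lambda,r)$ on $[0,T]$. Proposition \ref{low} improves the first bound to $\Lambda_0/2$. Moreover $\Gamma\lesssim1$, so \eqref{N3} and Bernstein's inequality give, for every interval $I\subset[0,T]$,
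\begin{equation}\label{small}
\|v\|_{L^6(I\times\T)}\lesssim\sum_M\min\big(|I|^{\frac16}M^{\frac13},M^{-\frac r2}\big)\lesssim|I|^{\delta'}
\end{equation}
with $\delta'>0$. This improves the second bound if $T$ is small. By continuity, both bounds hold up to a time $T=T(s,R,\cK)$, as long as the solution exists.

Let $r'>0$ be arbitrary. By \eqref{small}, we can apply Proposition \ref{low} with $r'$ in place of $r$ on a bounded number of subintervals. Hence $w^N$ exists on $[0,T]$, and
\begin{equation}\label{persist}
\|w^N\|_{L^\infty_TH^{r'+1}}\lesssim1+\|P_{\le N}w_0\|_{H^{r'+1}} .
\end{equation}

Let $u^N$ be the smooth solutions given by Lemma \ref{equiv}(a). As in Section \ref{Sex}, for large $N$ and after decreasing $T$, they take their values in $\cK'$. They satisfy \eqref{apriori} uniformly, because $|u_x|\sim|v|\circ Y$ and $Y_x\sim1$. Also $u^N(0)\to u_0$ in $H^s$, and $u^N_t$ is bounded in $L^2_TH^{-2}$ by \eqref{weak}. By the Arzel\`a-Ascoli theorem, a subsequence converges in $C([0,T];H^1)$ to a function $u$ satisfying \eqref{apriori}. Interpolating with the $L^6$ bound, we get $u^N_x\to u_x$ in $L^3((0,T)\times\T)$. So we can pass to the limit in \eqref{weak}, and $u$ is a solution.

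If $u_0\in H^{s'}$ with $s'>\frac32$, then $u\in L^\infty_TH^{s'}$ by \eqref{persist}. Theorem \ref{main}, applied on successive intervals, shows that $u\in C([0,T];H^{s'})$. \qed

\subsection{Proof of Corollary \ref{cor}}
If $\|u(t_n)\|_{H^s}$ were bounded along a sequence $t_n\to T^*$, Theorem \ref{second} would extend $u$ smoothly beyond $T^*$.

Suppose now that $u_x\in L^6((0,T^*)\times\T)$, and choose $\cK'$ with the closure of the range of $u$ in its interior. Conservation of energy bounds $w$ in $H^1$, and $v$ belongs to $L^6$. Thus $\eta\le\eta_0(\Lambda,2)$ on all intervals close enough to the final time. Proposition \ref{low} with $r=2$ then bounds $w$ in $H^3$. So $w$ can be continued, and hence so can $u$, which is a contradiction. \qed

\end{document}
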